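\documentclass{amsart}

\usepackage{amsmath,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\kS}{\mathfrak S}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{Epimorphisms of Fr\'echet algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a surjective homomorphism from a Fr\'echet algebra $A$ onto a semisimple Fr\'echet algebra $B$ is continuous if $A$ is topologically finitely generated over its centre, or if $B$ has no nonzero finite-dimensional ideal. The first case relies on Oka theory. We also show that the unrestricted statement is equivalent to the continuity of characters on all noncommutative Fr\'echet algebras.
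\end{abstract}

\maketitle

\section{Introduction}

\subsection{Johnson's theorem for Fr\'echet algebras}

Let $\theta:A\to B$ be a surjective homomorphism of complex Banach algebras. A theorem of Johnson \cite{Johnson} asserts that $\theta$ is continuous as soon as $B$ is semisimple.

Whether this remains true for Fr\'echet algebras is a long-standing problem of automatic continuity theory (see \cite[\S 4.10]{Dales} and \cite{Frago} for background). Here, a \textit{Fr\'echet algebra} is a complete Hausdorff topological algebra whose topology is defined by a sequence of submultiplicative seminorms. It need not be commutative or unital. The case $B=\C$ is the question raised by Michael \cite{Michael} in 1952.

Let us say that $A$ is \textit{topologically finitely generated over its centre} if its centre and finitely many other elements generate a dense subalgebra. Our main result is the following extension of Johnson's theorem.

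\begin{thm}[Theorem \ref{thJohnson}]
\label{thmain}
Let $\theta:A\to B$ be a surjective homomorphism of Fr\'echet algebras, with $B$ semisimple. Then $\theta$ is continuous in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $A$ is topologically finitely generated over its centre;
\item $B$ has no nonzero finite-dimensional ideal.
\end{enumerate}
\end{thm}

The class in (i) contains the commutative Fr\'echet algebras, the topologically finitely generated ones, their completed projective tensor products, and all quotients of these by closed ideals. Its members need not satisfy a polynomial identity.

Case (ii) puts no restriction on $A$. It applies to every infinite-dimensional prime semisimple Fr\'echet algebra $B$, such as the algebra of bounded operators on an infinite-dimensional Banach space. It also applies to the algebra of smooth matrix-valued functions on a connected manifold of positive dimension.

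We do not prove Johnson's theorem for all Fr\'echet algebras. We do identify exactly what is missing.

\begin{thm}[Theorem \ref{thequiv}]
\label{thequivintro}
The following assertions are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Every surjective homomorphism from a Fr\'echet algebra onto a semisimple Fr\'echet algebra is continuous.
\item Every character of a (possibly noncommutative) Fr\'echet algebra is continuous.
\end{enumerate}
\end{thm}

\subsection{Finite-dimensional representations}

Both theorems rest on the fact that a discontinuity can always be detected on a matrix factor of the target.

\begin{thm}[Theorem \ref{thfactor}]
\label{thfactorintro}
Let $\theta:A\to B$ be a discontinuous surjective homomorphism of Fr\'echet algebras, with $B$ semisimple. Then $B$ has a direct factor $I\simeq M_d(\C)$ such that the induced homomorphism $A\to I$ is discontinuous.
\end{thm}

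This settles case (ii) of Theorem \ref{thmain} and reduces case (i) to the next statement.

\begin{thm}[Theorem \ref{threp}]
\label{threpintro}
Let $A$ be a Fr\'echet algebra that is topologically finitely generated over its centre. Every surjective homomorphism $A\to M_d(\C)$ is continuous.
\end{thm}

By Burnside's theorem, this means that the finite-dimensional irreducible representations of $A$ are continuous. The commutative form of Michael's problem is the special case where $A$ equals its centre.

\subsection{Previous works}

The proofs of Johnson's theorem by Aupetit \cite{Aupetit} and Ransford \cite{Ransford} start from the bound $r(\theta(a))\leq\|a\|$ for the spectral radius. Spectra in Fr\'echet algebras may be unbounded, so this input is lost. It can be recovered when the group of units is open, a setting studied by Fragoulopoulou \cite{Frago}. In another direction, Carpenter \cite{Carpenter} proved that isomorphisms between commutative semisimple Fr\'echet algebras are continuous.

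As for characters, Arens \cite{Arens} proved their continuity on topologically finitely generated commutative Fr\'echet algebras. His lemma on dense ideals (Lemma \ref{lemArens}) is used below. Dixon and Esterle \cite{DE} discovered the link between Michael's problem and entire maps of several variables with nondense range. The closest precedent for Theorem \ref{threpintro} is Benoist's proof \cite{Benoist} that the characters of the algebra of holomorphic functions on any Stein space are continuous. He uses Oka theory to construct a holomorphic map to $\C^2$ with finite-dimensional fibres. The idea of controlling all characters by one pair of functions built in this way comes from there.

The proof of Theorem \ref{thfactorintro} adapts two classical arguments. One is the gliding hump behind the stability lemma of Jewell and Sinclair \cite{JS}, of which Thomas \cite{Thomas} gave a version for Fr\'echet spaces. The other is Kaplansky's study \cite{Kaplansky} of Banach algebras whose elements have finite spectrum.

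\subsection{Entire maps that are large on a flag}

Let us explain the proof of Theorem \ref{threpintro}. The kernel $N$ of a discontinuous surjection $A\to M_d(\C)$ is dense. By Arens' lemma, it suffices to find \textit{finitely many} elements of $N$ that generate a dense right ideal.

Finitely many relations between the generators of $A$ reduce this problem to a commutative one. Density of $N$ then provides a sequence $(x_k)$ in $N$ that tends to $1$ in the commutative algebra thus obtained. We substitute it into a compatible sequence of entire maps $F_k:\C^k\to\C^2$ whose values on $\{z_1=\dots=z_n=0\}$ have norm $>n$. These maps exist because the complement of a closed ball in $\C^2$ is an Oka manifold, by a theorem of Kusakabe \cite{Kusakabe}. In the limit, one gets a pair $a=(a_1,a_2)$ that has norm $\geq n$ wherever $x_1,\dots,x_n$ vanish. If $\lambda\in\C^2$ is the value of $a$ modulo $N$ and $n>\|\lambda\|$, then $a-\lambda,x_1,\dots,x_n$ have no common zero, as required.

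\subsection{Structure of the article}

The maps $F_k$ are constructed in Section \ref{secOka}. They are used in Section \ref{secrep} to prove Theorem \ref{threpintro}. Section \ref{secsep}, which is independent of the previous two, contains the proof of Theorem \ref{thfactorintro}. Theorems \ref{thmain} and \ref{thequivintro} are deduced in Section \ref{secmain}.

\subsection{Conventions}
\label{parconv}

Algebras are associative and complex, homomorphisms are $\C$-linear, and ideals are two-sided unless otherwise specified. An algebra is \textit{semisimple} if its Jacobson radical vanishes. A \textit{character} is a nonzero homomorphism to $\C$. The norm on $\C^2$ is the Euclidean one.

We endow each Fr\'echet algebra $A$ with an increasing sequence $(\|\cdot\|_n)_{n\geq1}$ of submultiplicative seminorms defining its topology. Let $q_n:A\to A_n$ be the map to the Banach algebra obtained by separated completion for $\|\cdot\|_n$. Then $A=\varprojlim A_n$ (see \cite[Theorem 5.1]{Michael}). If $A$ is unital, we write $\sigma_n(x)$ for the spectrum of $q_n(x)$ in $A_n$. These compact sets increase with $n$. By uniqueness of inverses, $x$ is invertible if and only if all the $q_n(x)$ are.

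\section{Entire maps avoiding balls}
\label{secOka}

\subsection{Preliminaries on Oka manifolds}

We refer to \cite[Chapter 5]{Forstneric} for the theory of Oka manifolds. Only the following two facts are needed.

\begin{thm}[{\cite[Corollary 1.3]{Kusakabe}}, see also \cite{FW}]
\label{thKusakabe}
If $m\geq2$, the complement of a compact polynomially convex subset of $\C^m$ is an Oka manifold.
\end{thm}

\begin{thm}[{\cite[Theorem 5.4.4]{Forstneric}}]
\label{thinterpolation}
Let $T$ be a reduced closed analytic subset of a Stein manifold $X$, and let $\Omega$ be an Oka manifold. A holomorphic map $T\to\Omega$ that extends to a continuous map $X\to\Omega$ also extends to a holomorphic map $X\to\Omega$.
\end{thm}

\subsection{The maps $F_k$}

\begin{prop}
\label{propF}
There exist holomorphic maps $F_k:\C^k\to\C^2$, for $k\geq0$, such that:
\begin{enumerate}[label=(\roman*)]
\item $F_{k+1}(z_1,\dots,z_k,1)=F_k(z_1,\dots,z_k)$;
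\item $\|F_k(z)\|>n$ whenever $1\leq n\leq k$ and $z_1=\dots=z_n=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\Omega_0:=\C^2$ and $\Omega_n:=\{w\in\C^2\mid \|w\|>n\}$ for $n\geq1$. These manifolds are connected and Oka (see Theorem \ref{thKusakabe}). Take $F_0:=0$, and suppose that $F_k$ has been constructed. Consider the subspaces
$$H:=\{z_{k+1}=1\}\quad\textrm{and}\quad L_n:=\{z_1=\dots=z_n=0\}\quad(0\leq n\leq k+1)$$
of $\C^{k+1}$. View $F_k$ as a map on $H$. It sends $L_n\cap H$ to $\Omega_n$.

We construct holomorphic maps $g_n:L_n\to\Omega_n$, by downward induction on $n$, such that $g_n=F_k$ on $L_n\cap H$ and, for $n\leq k$, such that $g_n=g_{n+1}$ on $L_{n+1}$. The map $F_{k+1}:=g_0$ will then satisfy (i) and (ii).

The point $L_{k+1}$ does not lie on $H$, so we may send it to any point of $\Omega_{k+1}$. Assume that $n\leq k$ and that $g_{n+1}$ has been constructed. Set
$$T:=L_{n+1}\cup(L_n\cap H)\subset L_n.$$
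The maps $g_{n+1}$ and $F_k$ agree on $L_{n+1}\cap H$, so they define a map $g:T\to\Omega_n$.

If $n=k$, then $T$ consists of two points of a line. As $\Omega_n$ is path-connected, $g$ extends continuously to $L_n$.

If $n<k$, choose coordinates $(u,v,w)$ on $L_n$ with $u=z_{n+1}$ and $v=z_{k+1}-1$, so that $T=\{uv=0\}$. The map $g$ is holomorphic, being the restriction to $T$ of
$$(u,v,w)\mapsto g(0,v,w)+g(u,0,w)-g(0,0,w).$$
Moreover, $L_n$ retracts continuously onto $T$: subtract $\min(|u|,|v|)$ from the moduli of $u$ and $v$, and keep their arguments and $w$ unchanged. So $g$ again extends to a continuous map $L_n\to\Omega_n$.

In both cases, Theorem \ref{thinterpolation} provides $g_n$.
\end{proof}

\section{Continuity of finite-dimensional representations}
\label{secrep}

After recalling two lemmas on right ideals in \S\ref{parideals}, we substitute elements of a commutative Fr\'echet algebra into the maps $F_k$ in \S\ref{parsubst}, and we prove Theorem \ref{threp} in \S\ref{parcentre}.

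\subsection{Finitely generated right ideals}
\label{parideals}

The first lemma is due to Arens \cite{Arens}. We give its proof to make clear that commutativity plays no role.

\begin{lem}
\label{lemArens}
In a unital Fr\'echet algebra $A$, a dense finitely generated right ideal is equal to $A$.
\end{lem}

\begin{proof}
Let $y_1,\dots,y_r$ be generators. For $c\in A^r$, write $y\cdot c:=\sum_iy_ic_i$ and $\|c\|_n:=\max_i\|c_i\|_n$. By density, there exist $c^{(n)}\in A^r$ such that $e_n:=1-y\cdot c^{(n)}$ satisfies $\|e_n\|_n\leq\frac12$. Set $M_n:=2\|c^{(n)}\|_n$ and $d_0:=1$. Choose $m_n\geq1$ inductively so that
$$d_n:=e_n^{m_n}d_{n-1}\quad\textrm{satisfies}\quad\|d_n\|_n\leq\frac{2^{-n}}{1+M_{n+1}}.$$
Define $b^{(n)}:=c^{(n)}(1+e_n+\dots+e_n^{m_n-1})$. Then $\|b^{(n)}\|_n\leq M_n$ and $y\cdot b^{(n)}=1-e_n^{m_n}$. As $\|b^{(n)}d_{n-1}\|_{n-1}\leq2^{1-n}$ for $n\geq2$, the series $b:=\sum_{n\geq1}b^{(n)}d_{n-1}$ converges in $A^r$. Finally, $y\cdot b=\sum_{n\geq1}(d_{n-1}-d_n)=1$.
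\end{proof}

The second lemma is the analogue for algebras of Schreier's lemma on subgroups of finite index.

\begin{lem}
\label{lemSchreier}
Let $J$ be a proper ideal of finite codimension in a finitely generated unital algebra $P$. Then $J$ is finitely generated as a right ideal.
\end{lem}

\begin{proof}
Let $V$ be a linear complement of $J$ containing $1$, and let $\rho:P\to V$ be the projection. Let $J'\subset J$ be the right ideal generated by the $vy-\rho(vy)$, where $v$ runs over a basis of $V$ and $y$ over a finite set of generators of $P$. The subspace $V+J'$ contains $1$ and is stable under right multiplication by these generators. Hence $V+J'=P$, and $J'=J$.
\end{proof}

\subsection{Substituting into the maps $F_k$}
\label{parsubst}

Let $C$ be a commutative unital Fr\'echet algebra and let $F$ be an entire function on $\C^k$. For $x\in C^k$, the Taylor series of $F$ converges absolutely in each seminorm to an element $F(x)\in C$, which depends continuously on $x$. If $\gamma$ is a continuous character of $C$, then $\gamma(F(x))=F(\gamma(x))$.

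\begin{prop}
\label{propsubst}
Let $C$ be a commutative unital Fr\'echet algebra, and let $\Sigma\subset C$ be a subset whose closure contains $1$. There exist $a_1,a_2\in C$ and a sequence $(x_k)_{k\geq1}$ in $\Sigma$ such that, for all $\lambda\in\C^2$ and all integers $n>\|\lambda\|$, the elements
\begin{equation}
\label{eqtuple}
a_1-\lambda_1,\quad a_2-\lambda_2,\quad x_1,\ \dots,\ x_n
\end{equation}
generate a dense ideal of $C$.
\end{prop}

\begin{proof}
By Proposition \ref{propF} (i) and continuity, one can choose the $x_k\in\Sigma$ inductively so close to $1$ that both components of
$$F_k(x_1,\dots,x_k)-F_{k-1}(x_1,\dots,x_{k-1})$$
have seminorm $\|\cdot\|_k$ at most $2^{-k}$. The sequence $F_k(x_1,\dots,x_k)$ then has a limit $a=(a_1,a_2)$ in $C^2$.

Suppose that a continuous character $\gamma$ of $C$ vanishes on all the elements \eqref{eqtuple}. Then
$$\lambda=\gamma(a)=\lim_{k\to\infty}F_k(0,\dots,0,\gamma(x_{n+1}),\dots,\gamma(x_k)).$$
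Proposition \ref{propF} (ii) yields $\|\lambda\|\geq n$, which is absurd. By Gelfand theory, the images of the elements \eqref{eqtuple} therefore generate the unit ideal of each Banach algebra $C_m$. As $q_m(C)$ is dense in $C_m$, the ideal that they generate in $C$ is dense for each seminorm $\|\cdot\|_m$, hence is dense.
\end{proof}

\subsection{Algebras that are finitely generated over their centre}
\label{parcentre}

\begin{thm}
\label{threp}
Let $A$ be a Fr\'echet algebra that is topologically finitely generated over its centre. Every surjective homomorphism $\pi:A\to M_d(\C)$ is continuous.
\end{thm}

\begin{proof}
After adjoining a unit to $A$, we may assume that $A$ and $\pi$ are unital. Suppose that $\pi$ is discontinuous. Its kernel $N$ is then not closed. Being a maximal ideal, it is dense.

Let $Z$ be the centre of $A$. Choose a finitely generated unital subalgebra $P\subset A$ such that the subalgebra $ZP$, spanned by the products $zp$, is dense. Enlarging $P$, we may assume that it contains lifts $\varepsilon_{ij}$ of the matrix units of $M_d(\C)$. By Lemma \ref{lemSchreier}, the ideal $J:=P\cap N$ of $P$ is generated as a right ideal by finitely many elements $y_1,\dots,y_r$.

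Let $K$ be the closure of $\sum_iy_iA$. It is also the closure of $\sum_iy_iZP=ZJ$, which is an ideal of $ZP$. So $K$ is a closed two-sided ideal of $A$. It is proper by Lemma \ref{lemArens}, because the $y_i$ belong to $N$. Denote by $x\mapsto\bar x$ the quotient map to the Fr\'echet algebra $A/K$, and let $C\subset A/K$ be the closure of the image of $Z$. This is a commutative unital Fr\'echet algebra. We stress that $\pi$ is not known to vanish on $K$.

Consider the continuous linear map $E:A\to A$ defined by
$$E(x):=\sum_{i=1}^d\varepsilon_{i1}\,x\,\varepsilon_{1i}.$$
It preserves every ideal of $A$, and it satisfies
\begin{equation}
\label{eqE}
\pi(E(x))=\pi(x)_{11}\cdot1.
\end{equation}
For $p\in P$, it follows that $E(p)-\pi(p)_{11}\in J$. Hence, for $z\in Z$,
$$\overline{E(zp)}=\bar z\,\overline{E(p)}=\pi(p)_{11}\,\bar z.$$
By density of $ZP$, the map $E$ induces a continuous projection of $A/K$ onto $C$. In particular, the image of $E(A)$ in $A/K$ is exactly $C$.

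Let $\Sigma\subset C$ be the image of $E(N)$. Since $N$ is dense and $\overline{E(1)}=1$, the closure of $\Sigma$ contains $1$. Apply Proposition \ref{propsubst}, and lift the elements that it provides to $a_1,a_2\in E(A)$ and to $x_k\in E(N)\subset N$. By \eqref{eqE}, there exists $\lambda\in\C^2$ such that $\pi(a_i)=\lambda_i\cdot1$ for $i=1,2$. Fix an integer $n>\|\lambda\|$, and let $R$ be the right ideal of $A$ generated by
$$y_1,\ \dots,\ y_r,\quad a_1-\lambda_1,\quad a_2-\lambda_2,\quad x_1,\ \dots,\ x_n.$$
All these elements lie in $N$, so $R\subset N$.

The closure of $R$ contains $K$. Its image in $A/K$ is therefore closed. This image contains a dense ideal of $C$, hence contains $1$. Thus $R$ is dense in $A$. Lemma \ref{lemArens} now shows that $R=A$, which contradicts $R\subset N$.
\end{proof}

\section{The separating ideal}
\label{secsep}

Let $\theta:A\to B$ be a surjective homomorphism of unital Fr\'echet algebras. Its \textit{separating ideal} is
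$$\kS:=\{b\in B\mid\textrm{there exists a sequence }a_k\to0\textrm{ in }A\textrm{ with }\theta(a_k)\to b\}.$$
It is a closed subspace of $B$, and it is an ideal because $\theta$ is onto. By the closed graph theorem, $\theta$ is continuous if and only if $\kS=0$. In this section, $q_n$ and $\sigma_n$ refer to the algebra $B$.

\subsection{Finiteness of spectra}

\begin{prop}
\label{propfinite}
The set $\sigma_n(s)$ is finite for all $s\in\kS$ and all $n\geq1$.
\end{prop}

\begin{proof}
Otherwise, the boundary of the compact set $\sigma_n(s)$ contains a sequence $(\lambda_k)_{k\geq1}$ of distinct nonzero numbers. The element $q_n(s)-\lambda_k$ of $B_n$ is a noninvertible limit of invertible elements, so it is not right invertible. The closure of the right ideal that it generates is therefore proper. By the Hahn--Banach theorem, there exist a linear form $\varphi_k$ on $B$ and a constant $c_k>0$ such that
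$$\varphi_k(1)=1,\quad\varphi_k((s-\lambda_k)B)=0\quad\textrm{and}\quad|\varphi_k(b)|\leq c_k\|b\|_n\ \textrm{ for all }b\in B.$$
In particular, $\varphi_k(p(s)b)=p(\lambda_k)\varphi_k(b)$ for every polynomial $p$ and every $b\in B$.

Choose $t\in A$ with $\theta(t)=s$. For $1\leq l\leq k$, set $p_{l,k}(X):=\prod_{l\leq j<k}(X-\lambda_j)$. We choose $d_k\in A$ inductively so that
\begin{align}
\label{eqsmall}
&\|p_{l,k}(t)d_k\|_k\leq2^{-k}\quad\textrm{for }1\leq l\leq k,\\
\label{eqlarge}
&\Big|\sum_{j=1}^kp_{1,j}(\lambda_k)\,\varphi_k(\theta(d_j))\Big|\geq kc_k.
\end{align}
This is possible because $p_{1,k}(\lambda_k)\neq0$ and because $\varphi_k\circ\theta$ is unbounded on every neighbourhood of $0$ in $A$. Indeed, for all $M\in\C$, one has $Ms\in\kS$ and $\varphi_k(Ms)=M\lambda_k$.

By \eqref{eqsmall}, the series $r_l:=\sum_{j\geq l}p_{l,j}(t)d_j$ converges in $A$ for every $l\geq1$, and
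$$r_1=\sum_{j=1}^kp_{1,j}(t)d_j+p_{1,k+1}(t)\,r_{k+1}.$$
Apply $\varphi_k\circ\theta$ to this finite sum. The last term is sent to $0$, since $p_{1,k+1}(\lambda_k)=0$. We deduce from \eqref{eqlarge} that $\|\theta(r_1)\|_n\geq k$. As $k$ is arbitrary, this is a contradiction.
\end{proof}

\subsection{Idempotents}
\label{paridem}

Fix $s\in\kS$ and $\lambda\in\C$. As $\sigma_n(s)$ is finite, one can form the Riesz idempotent of $q_n(s)$ at $\lambda$. It is nonzero exactly when $\lambda\in\sigma_n(s)$. These idempotents are compatible with the maps $B_{n+1}\to B_n$, so they define an idempotent $e(s,\lambda)\in B$. Distinct values of $\lambda$ give orthogonal idempotents. If $\lambda\neq0$, Runge's theorem shows that $e(s,\lambda)$ lies in the closure of $s\,\C[s]$, hence in $\kS$.

The construction of $e(s,\lambda)$ also applies in the corner $eBe$ of an idempotent $e\in\kS$. This corner is a Fr\'echet algebra with unit $e$, and its $n$-th completion is $q_n(e)B_nq_n(e)$. The spectrum of an element $x\in eBe$ in this completion is contained in $\sigma_n(x)$, so it is finite.

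\begin{lem}
\label{lemorth}
Fix $n\geq1$. There is no infinite sequence $(e_k)$ of pairwise orthogonal idempotents of $\kS$ such that $q_n(e_k)\neq0$ for all $k$.
\end{lem}

\begin{proof}
Given such a sequence, choose distinct scalars $\mu_k$ so small that $s:=\sum_k\mu_ke_k$ converges in $\kS$. Since $(s-\mu_k)e_k=0$, one has $\mu_k\in\sigma_n(s)$ for all $k$. This contradicts Proposition \ref{propfinite}.
\end{proof}

Call an idempotent $e\in\kS$ \textit{$n$-primitive} if $q_n(e)\neq0$ and if $e$ is not the sum of two orthogonal idempotents of $\kS$ whose images by $q_n$ are both nonzero.

\begin{lem}
\label{lemprim}
Fix $n\geq1$.
\begin{enumerate}[label=(\roman*)]
\item Any idempotent $e\in\kS$ with $q_n(e)\neq0$ is a finite sum of pairwise orthogonal $n$-primitive idempotents.
\item If $e$ is $n$-primitive and $x\in eBe$, the spectrum of $q_n(x)$ in $q_n(e)B_nq_n(e)$ is a single point.
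\end{enumerate}
\end{lem}

\begin{proof}
If (i) fails for $e$, then $e=e'+e''$, where $e'$ and $e''$ are orthogonal idempotents of $\kS$ with nonzero images in $B_n$, and where (i) fails for $e'$. Repeat the argument with $e'$. The successive idempotents $e''$ contradict Lemma \ref{lemorth}.

If the spectrum in (ii) had at least two points, the Riesz idempotent of $x$ in $eBe$ at one of them and its complement in $eBe$ would contradict the $n$-primitivity of $e$.
\end{proof}

\begin{prop}
\label{propminimal}
If $B$ is semisimple and $\kS\neq0$, there exists a nonzero idempotent $f\in\kS$ such that $fBf=\C f$.
\end{prop}

\begin{proof}
As the ideal $\kS$ is not contained in $\rad(B)=0$, there exists $s\in\kS$ such that $1-s$ is not invertible. Then $1\in\sigma_n(s)$ for some $n$. After discarding finitely many seminorms, we may assume that $n=1$. Applying Lemma \ref{lemprim} (i) to $e(s,1)$ yields a $1$-primitive idempotent $f_1$.

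Given an $n$-primitive idempotent $f_n$, write it as a sum of orthogonal $(n+1)$-primitive idempotents. Exactly one of the summands has a nonzero image in $B_n$. Call it $f_{n+1}$, so that $q_n(f_{n+1})=q_n(f_n)$. The sequence $(f_n)$ converges to an idempotent $f\in\kS$ such that $q_n(f)=q_n(f_n)\neq0$ for all $n$.

Set $D:=fBf$, with completions $D_n=q_n(f_n)B_nq_n(f_n)$. If $x\in D$, then $q_n(x)=q_n(f_nxf_n)$. By Lemma \ref{lemprim} (ii), its spectrum in $D_n$ is a single point. As these spectra increase with $n$, this point $\tau(x)$ is independent of $n$.

Suppose that $\tau(x)=0$. Then $q_1(x)$ is quasinilpotent, hence not left invertible in $D_1$. Consequently, $\tau(yx)=0$ for all $y\in D$, and $f-yx$ is invertible in $D$ (see \S\ref{parconv}). This shows that $x\in\rad(D)=f\rad(B)f=0$. Applying this to $x-\tau(x)f$, for an arbitrary $x\in D$, gives $D=\C f$.
\end{proof}

\subsection{Matrix factors}

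In the next statement, the algebras need not be unital.

\begin{thm}
\label{thfactor}
Let $\theta:A\to B$ be a discontinuous surjective homomorphism of Fr\'echet algebras, with $B$ semisimple. There exists a central idempotent $e\in B$ such that $eB\simeq M_d(\C)$ for some $d\geq1$ and such that the surjective homomorphism $A\to eB$ given by $a\mapsto e\,\theta(a)$ is discontinuous.
\end{thm}

\begin{proof}
Adjoining units to $A$ and $B$ preserves the hypotheses and does not change $\kS$. Since the idempotent $e$ will be found in $\kS$, we may assume that $A$ and $B$ are unital. One has $\kS\neq0$. Let $f$ be as in Proposition \ref{propminimal}, and fix $n$ with $q_n(f)\neq0$.

Multiplication defines a pairing
\begin{equation}
\label{eqpairing}
fB\times Bf\to fBf=\C f.
\end{equation}
It is nondegenerate. Indeed, if $u\in Bf$ satisfies $fBu=0$, then the left ideal $Bu$ has square zero, so $u\in\rad(B)=0$. The argument for the other variable is symmetric.

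Let $u_1,\dots,u_k\in Bf$ and $v_1,\dots,v_k\in fB$ be such that $v_iu_j=\delta_{ij}f$. If the $u_i$ do not span $Bf$, this system can be enlarged: choose $u_{k+1}\in Bf$ nonzero and annihilated by all the $v_i$, choose $v\in fB$ with $vu_{k+1}=f$, and set $v_{k+1}:=v-\sum_{i\leq k}vu_iv_i$. The $u_iv_i$ are pairwise orthogonal idempotents of $\kS$. Their images in $B_n$ are nonzero, because $f=v_i(u_iv_i)u_i$. By Lemma \ref{lemorth}, the process must stop. It does so with dual bases $(u_i)_{1\leq i\leq d}$ and $(v_i)_{1\leq i\leq d}$ for \eqref{eqpairing}.

The ideal $I\subset\kS$ generated by $f$ is spanned by the $u_iv_j$, which form a system of matrix units. Hence $I\simeq M_d(\C)$. Let $e$ be the unit of $I$. For all $b\in B$, one has $eb=ebe=be$, so $e$ is central and $I=eB$. Finally, as $e\in\kS$, there is a sequence $a_k\to0$ with $\theta(a_k)\to e$. Then $e\,\theta(a_k)\to e\neq0$, which proves the last assertion.
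\end{proof}

\section{Continuity of epimorphisms}
\label{secmain}

\subsection{The main theorem}

\begin{thm}
\label{thJohnson}
Let $\theta:A\to B$ be a surjective homomorphism of Fr\'echet algebras, with $B$ semisimple. If $A$ is topologically finitely generated over its centre, or if $B$ has no nonzero finite-dimensional ideal, then $\theta$ is continuous.
\end{thm}

\begin{proof}
If $\theta$ were discontinuous, Theorem \ref{thfactor} would provide an ideal $eB\simeq M_d(\C)$ of $B$ and a discontinuous surjective homomorphism $A\to eB$. The former is excluded by the second hypothesis. The latter is excluded by the first, in view of Theorem \ref{threp}.
\end{proof}

\begin{rem}
The surjectivity in Theorem \ref{threp} and the semisimplicity in Theorem \ref{thJohnson} cannot be omitted. Let $V$ be an infinite-dimensional Banach space with the zero product, and let $\ell$ be a discontinuous linear form on $V$. Then $(\mu,v)\mapsto\mu+\ell(v)X$ is a discontinuous homomorphism from the commutative Banach algebra $\C\oplus V$ onto $\C[X]/(X^2)$, and the latter algebra embeds in $M_2(\C)$.
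\end{rem}

\subsection{Reduction to characters}

\begin{thm}
\label{thequiv}
The following assertions are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Every surjective homomorphism from a Fr\'echet algebra onto a semisimple Fr\'echet algebra is continuous.
\item Every character of a Fr\'echet algebra is continuous.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (ii) is a special case of (i). Assume (ii). By Theorem \ref{thfactor}, it suffices to show that every surjective homomorphism $\pi:A\to M_d(\C)$ is continuous.

Let $\varepsilon_{ij}\in A$ be lifts of the matrix units. Endow the Fr\'echet space $A$ with the associative product $x*y:=x\,\varepsilon_{11}\,y$. The seminorms $(1+\|\varepsilon_{11}\|_n)\|\cdot\|_n$ are submultiplicative for $*$ and define the topology of $A$, so $(A,*)$ is a Fr\'echet algebra. The linear form $\chi(x):=\pi(x)_{11}$ satisfies $\chi(x*y)=\chi(x)\chi(y)$. It is therefore continuous by (ii). So are all the entries $\pi(x)_{ij}=\chi(\varepsilon_{1i}\,x\,\varepsilon_{j1})$ of $\pi$.
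\end{proof}

\begin{rem}
Finite generation over the centre is used only in the proof of Theorem \ref{threp}, where finitely many elements $y_1,\dots,y_r$ of the kernel allow us to pass to the commutative algebra $C$. For an arbitrary Fr\'echet algebra, infinitely many commutation relations may be needed, and Lemma \ref{lemArens} no longer applies. This is why our argument does not prove Theorem \ref{thequiv} (ii) in general.
\end{rem}

\end{document}
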